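\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{main}{Main Theorem}
\newtheorem*{cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\nw}{\nabla_\omega}
\newcommand{\cS}{\mathcal{S}_\Lambda}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sR}{\mathsf{R}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Sharp rates of rotational symmetry]
{Sharp rates of rotational symmetry at cylindrical singularities of mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
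We determine the rate at which mean curvature flow (\textsc{mcf}) becomes rotationally symmetric at a singularity modeled on $\Sp^m\times\R^k$. No symmetry, nondegeneracy, or closeness of the initial data is assumed. At scale $\rho$, the scale-invariant asymmetry is $O(\rho^{\min\{1,2/m\}})$. This exponent is optimal, and the bound holds uniformly on all nearby necks. We identify the leading term, and we show that any asymmetry of finite order decays at one of an explicit list of rates, with explicit logarithmic factors.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the asymmetry of a hypersurface that forms a cylindrical singularity under mean curvature flow (\textsc{mcf}). We find its exact order and its leading term. Throughout, the singularity occurs at the origin at time $0$, and $\tau:=-\log(-t)$.

Rotationally symmetric neckpinches were analyzed by Huisken \cite{Hu90}, Angenent--Vel\'azquez \cite{AV97}, and Gang--Sigal \cite{GS09}. Gang, Knopf, and Sigal \cite{GKS} treated surfaces in $\R^3$ that are close to a model neck and have two discrete symmetries. They proved that the angular derivatives of the rescaled radius are $O(\tau^{-33/20})$. Gang--Knopf \cite{GK15} removed the discrete symmetries. For arbitrary cylindrical singularities, Colding--Minicozzi \cite{CM15} proved that the limiting cylinder is unique, and Sun--Xue \cite{SX} found the term of order $\tau^{-1}$. If that term is nonzero in every axial direction, the singularity is called nondegenerate. Nondegenerate neckpinches are stable \cite{CDS}, and in $\R^3$ they are generic among first-time neckpinches \cite{Sz}. Bamler--Lai \cite{BL1} developed expansions to every order in $\tau^{-1}$.

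Two earlier results on exponentially small terms are closest to ours. Choi--Daskalopoulos--\v{S}e\v{s}um \cite{CDS} use a symmetry improvement argument, of the kind introduced by Brendle--Choi \cite{BC19}, to bound the asymmetry by a small power of the scale. Sun--Wang--Xue \cite{SWX2} treat fully degenerate singularities, where the whole flow converges exponentially. In that case they identify the leading eigenfunctions and relate them to the curvature of the singular set. Part~\textsc{(i)} of our theorem extends their description of the asymmetric modes to all cylindrical singularities. The difficulty is that the asymmetry is then exponentially smaller than the symmetric part of the solution, and that the symmetric part perturbs the linearized equation by a nonintegrable term of order $\tau^{-1}$.

Our analysis has three parts. The first is a barrier argument, which shows that the asymmetry cannot concentrate near the axis, where the flow may be singular. It relies on the mean convex neighborhood theorem \cite{CHH22,BL2} and on the maximum principle for a Jacobi field divided by the mean curvature, an idea used in \cite{BC19}. Different nonconcentration estimates play a similar role in \cite{SWX1,SWX2,BL2}. The second part shows that the distance to the cylinder is square integrable in $\tau$, uniformly over all necks. The third part shows that the term of order $\tau^{-1}$ has no first-order effect on the slowest asymmetric modes, so that square integrability suffices for the endpoint exponent.
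\smallskip

We now fix notation. Let $n=m+k$ with $m,k\geq1$, and write points of $\R^{n+1}$ as $x=(z,y)\in\R^{m+1}\times\R^k$, with $z=r\omega$ and $\omega\in\Sp^m$. A bar denotes the average over $\omega$. Near a cylindrical singularity, the time slices are the level sets $\{U=t\}$ of an \emph{arrival time} function $U$ (Proposition~\ref{Arrival}). The arrival time of the shrinking cylinder is $U_0:=-|z|^2/2m$. With $\varrho:=\sqrt{2m}$, the rescaled slice $e^{\tau/2}\{U=-e^{-\tau}\}$ is locally a graph
\[r=\varrho\,\big(1+u(\omega,y,\tau)\big).\]
By \cite{SX} (see also Proposition~\ref{Normal}), after a rotation of $\R^k$ there is a set $I\subset\{1,\dots,k\}$, possibly empty, such that $u=\frac1{4\tau}\sum_{i\in I}(y_i^2-2)+o(\tau^{-1})$.

Let $Y_\ell$ denote a spherical harmonic of degree $\ell$. Let $H_\alpha(y)$ be the Hermite polynomial with leading term $y^\alpha$ for the weight $e^{-|y|^2/4}$. We say that $Y_\ell H_\alpha$ has \emph{degree} $d_\ell+|\alpha|$, where
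\[d_\ell:=\ell(\ell+m-1)/m.\]
If $\vp$ is a linear combination of such functions of degree $d$, we set
\[P_\vp(r\omega,y):=2(r/\varrho)^d\,\vp(\omega,\varrho y/r).\]
We say that the asymmetry has \emph{profile} $(\vp,d,p)$ if
\begin{equation}\label{Profile}
\begin{aligned}
u-\bar u&=\tau^pe^{(1-d/2)\tau}\big(\vp+o(1)\big)&&\text{in $C^\infty_{\rm loc}$ as $\tau\to\infty$},\\
U-\bar U&=\big|2\log|x|\big|^p\big(P_\vp(x)+o(|x|^d)\big)&&\text{as $x\to0$}.
\end{aligned}
\end{equation}
The second line describes a full space-time neighborhood of the singularity, including times $t\geq0$. Finally, $U$ has an \emph{$\ve$-neck at $(x_0,\rho)$} if for some $O\in\mathrm O(n+1)$, the function $\rho^{-2}\big(U(x_0+\rho O\,\cdot\,)-U(x_0)\big)$ is within $\ve$ of $U_0$ in $C^1(B_1)$.

\begin{main}
Suppose that a unit-regular integral Brakke flow in $\R^{n+1}$, defined on an open time interval, has the multiplicity-one cylinder $\{|z|=\sqrt{-2mt}\}$ as a tangent flow at the origin. Let $\sigma:=\min\{1,2/m\}$.

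\textsc{(i)} The asymmetry has a profile $(\vp,2+\sigma,0)$, possibly with $\vp=0$. Here $P_\vp$ equals $P_\sK$ if $m=1$, $P_\sK+P_\sB$ if $m=2$, and $P_\sB$ if $m\geq3$, where
\[P_\sK=\frac1{2m}\,z\cdot\Big(\sK(y,y)-\frac{|z|^2}{m}\tr\sK\Big),\qquad P_\sB=|z|^{2/m}\,\sB(z,z),\]
$\sK$ is an $\R^{m+1}$-valued symmetric form on $\R^k$, and $\sB$ is a trace-free symmetric form on $\R^{m+1}$.

\textsc{(ii)} There exist $\ve,\rho_0,C>0$ with the following property. If $U$ has an $\ve$-neck at $(x_0,\rho)$ with $|x_0|,\rho\leq\rho_0$, then there is a rigid motion $\Theta$ with $|\Theta(0)-x_0|\leq\rho/10$ and
\[\sup_{B_\rho}|\nw(U\circ\Theta)|\leq C\rho^{2+\sigma}.\]

\textsc{(iii)} Either $U-\bar U=O(|x|^N)$ for every $N$, or the asymmetry has a profile $(\vp,d,p)$ with $d\geq2+\sigma$ and $\vp\neq0$, where $\vp$ is a combination of functions $Y_\ell H_\alpha$ with
\[\ell\geq1,\qquad d_\ell+|\alpha|=d,\qquad (d_\ell-1)\sum_{i\in I}\alpha_i=p.\]

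\textsc{(iv)} For all $m$ and $k$, there are flows with $\vp\neq0$ in \textsc{(i)}. In $\R^3$, there is a nonempty open set of embedded tori whose flows form a neckpinch at the first singular time, and have $\sK\neq0$ at every neckpinch. For generic tori in this set, the first neckpinches are nondegenerate.
\end{main}

In $\R^3$, part~\textsc{(i)} assigns a curvature vector $\sK\in\R^2$ to the axis of every neckpinch, even an isolated one. The rescaled radius differs from its angular average by
\[\tfrac12\sqrt{-t}\,(\sK\cdot\omega)(y^2-2)+o(\sqrt{-t}).\]
At a nondegenerate neckpinch in $\R^3$, the rates in \textsc{(iii)} are
\[|t|^{(\ell^2+j-2)/2}\,\big|\log|t|\big|^{(\ell^2-1)j},\qquad \ell\geq1,\quad j\geq0,\quad \ell^2+j\geq3.\]
For the solutions of \cite{GKS}, symmetry forces $\sK=0$, and their rate $\tau^{-33/20}$ improves to the optimal rate $e^{-\tau}$.

\begin{cor}
Let $r=\sR(\xi,\theta,t)$ be a solution covered by the Main Theorem of \cite{GKS}, where $\xi$ is the axial coordinate and the singular time is $0$. Then
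\[|\partial_\theta\sR|\leq C\sR^3\quad\text{for all $(\xi,t)$ near $(0,0)$ with $t<0$}.\]
There is $c\in\mathbb C$ such that $\sR-\bar\sR=|t|^{3/2}\big(\mathrm{Re}(ce^{2i\theta})+o(1)\big)$, uniformly for bounded $\xi/\sqrt{-t}$. One has $c\neq0$ if the initial radius is even in $\theta$, nonincreasing for $0\leq\theta\leq\pi/2$, and not independent of $\theta$.
\end{cor}

We do not prove that the first alternative in \textsc{(iii)} forces exact symmetry. A related unique continuation statement is conjectured in \cite{SWX2}. Nor do we prove that every rate in \textsc{(iii)} occurs.

\section{Basic equations}\label{Basic}

For a ball $B\subset\R^{n+1}$, let $\cS(B)$ be the set of $U\in C^1(B)$ such that $\nabla U$ is $\Lambda$-Lipschitz and such that, on $\{\nabla U\neq0\}$, the function $U$ is smooth and solves
\begin{equation}\label{LevelSet}
\Delta U-\nabla^2U(\nu,\nu)=-1,\qquad \nu:=\nabla U/|\nabla U|.
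\end{equation}
This equation says that the level sets move by \textsc{mcf}. We set
\[U_\tau(x):=e^\tau U(e^{-\tau/2}x),\qquad Q_\tau:=U_\tau-U_0,\qquad w:=u-\bar u.\]
The rescaling preserves \eqref{LevelSet} and $\Lambda$. The next two propositions restate known results in this language. We derive them in Appendix~\ref{Known}.

\begin{proposition}\label{Arrival}
Under the hypothesis of the Main Theorem, there are a ball $B$ about the origin, a constant $\Lambda$, and $U\in\cS(B)$ whose level sets are the time slices of the flow in $B$. Moreover, $Q_\tau\to0$ in $C^1(B_1)$ as $\tau\to\infty$.
\end{proposition}

\begin{proposition}\label{Stable}
Given $\Lambda$ and $\ve>0$, there is $\ve'>0$ with the following property. Suppose that such an arrival time has $\ve'$-necks at $(x_0,\rho_1)$ and $(x_0,\rho_2)$, where $\rho_1<\rho_2$. Then it has an $\ve$-neck at $(x_0,\rho)$ for every $\rho\in[\rho_1,\rho_2]$, with the same matrix $O$ as at scale $\rho_1$.
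\end{proposition}

A radial graph $r=v(\omega,y,t)$ moves by \textsc{mcf} if and only if
\[\partial_tv=-\Delta F+|\nabla F|^{-2}\nabla^2F(\nabla F,\nabla F),\qquad F:=r-v.\]
The right side equals $\Delta_yv+v^{-2}\Delta_\omega v-m/v-v^{-3}|\nw v|^2$, up to terms at least cubic in the derivatives of $v$. Rescaling gives
\begin{equation}\label{Eq-u}
\partial_\tau u=Lu+\cN(u),\qquad L:=\Delta_y-\tfrac12y\cdot\nabla_y+\tfrac1{2m}\Delta_\omega+1,
\end{equation}
where $\cN$ is a smooth, rotation-equivariant function of $(u,\nabla u,\nabla^2u)$ with
\begin{equation}\label{Quadratic}
\cN(u)=-\tfrac12u^2-\tfrac1m u\Delta_\omega u-\tfrac1{2m}|\nw u|^2+O(|u|_2^3).
\end{equation}
Here $|u|_2:=\sup_\omega(|u|+|\nabla u|+|\nabla^2u|)$.

Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to the probability measure proportional to $e^{-|y|^2/4}\,d\omega\,dy$. The functions $Y_\ell H_\alpha$ give an orthogonal eigenbasis of $L$, and those of degree $d$ have eigenvalue $1-d/2$. All degrees lie in $\frac1m\mathbb Z$, so distinct eigenvalues differ by at least $1/2m$.

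\begin{lemma}\label{Graph}
Let $R_0:=10\sqrt m$. There is $c_0=c_0(n,\Lambda)>0$ with the following property. Let $B$ be the ball of radius $R_0$ about $(0,y_0)$, and suppose that $U_\tau\in\cS(B)$ and $\sup_B|Q_\tau|\leq c_0$. Then $u$ is defined and smooth on
\[\Xi:=\{(\omega,\,y/s,\,\tau-2\log s):\ |y-y_0|\leq1,\ 1\leq s\leq2\}.\]
At each point $(\omega,y_0,\tau)$, for every $j\geq0$ and with unweighted $L^2$ norms,
\begin{align*}
|\nabla^ju|&\leq C_j\|u\|_{L^2(\Xi)}\leq C_j'\sup_B|Q_\tau|,\\
|\nabla^jw|&\leq C_j\|w\|_{L^2(\Xi)}\leq C_j'\sup_B|\nw U_\tau|.
\end{align*}
At the corresponding point of $\{U_\tau=-1\}$, one has
\begin{equation}\label{Dictionary}
Q_\tau=2u+u^2,\qquad \nabla_yU_\tau=\lambda\nabla_yu,\qquad \nw U_\tau=\lambda\nw w,
\end{equation}
where $\lambda:=-\varrho\,\partial_rU_\tau=2+O(\sup_B|Q_\tau|^{1/2})$.
\end{lemma}

\begin{proof}
Interpolation gives $|\nabla Q_\tau|\leq C\sup_B|Q_\tau|^{1/2}$ away from $\partial B$. So the level sets $\{U_\tau=t\}$ with $-5\leq t\leq-1/2$ are radial graphs over $|y-y_0|\leq2$, with bounded $C^{1,1}$ norm in $(\omega,y,t)$. Differentiating $U_\tau(\varrho(1+u)\omega,y)=-1$ gives \eqref{Dictionary}. The same identities on the other level sets bound $|u|$ and $|\nw w|$ on $\Xi$. As $\bar w=0$, they also bound $|w|$.

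By Schauder theory, the graphs have bounded derivatives of all orders on a smaller set. Hence the difference of two such graphs solves a uniformly parabolic linear equation with bounded smooth coefficients, and it obeys the interior $L^2$--$C^j$ estimate. Comparing the flow with the cylinder gives the bound for $u$. Comparing it with its rotation by $O\in\mathrm{SO}(m+1)$ gives the bound for $u-u\circ O=w-w\circ O$. Averaging over $O$ gives the bound for $w$.
\end{proof}

\section{The symmetry estimates}

\subsection{Input}
Sections~\ref{Axis}--\ref{Asym} use only the following conditions, in which $0<T\leq\infty$ and $\ve>0$ is small.
\begin{itemize}
\item[{[A1]}] $U\in\cS(B_1)$.
\item[{[A2]}] $\sup_{B_1}(|Q_\tau|+|\nabla Q_\tau|)\leq\ve$ for $0\leq\tau\leq T$.
\item[{[A3]}] If $T=\infty$, then $Q_\tau\to0$ in $C^1(B_1)$.
\end{itemize}
We speak of the \emph{even case} if the level sets $\{U=-e^{-\tau}\}$, $0\leq\tau\leq T$, are invariant under $z\mapsto-z$. In the even case we redefine $\sigma:=2/m$.

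We measure the distance to the cylinder and the asymmetry by
\[D(\tau):=\sup_{B_1}\big(|Q_\tau|+|\nabla_yQ_\tau|\big),\qquad E(\tau):=\sup_{B_1}|\nw U_\tau|.\]
Both are at most $\ve$ on $[0,T]$. For $s\geq0$ and $1\leq R\leq e^{\tau/2}$, scaling gives
\begin{gather}
D(\tau+s)\leq e^sD(\tau),\qquad E(\tau+s)\leq e^sE(\tau),\label{Trivial}\\
\begin{aligned}
\sup_{B_R}\big(|Q_\tau|+|\nabla_yQ_\tau|\big)&\leq R^2D(\tau-2\log R),\\
\sup_{B_R}|\nw U_\tau|&=R^2E(\tau-2\log R).
\end{aligned}\label{Scaling}
\end{gather}

\subsection{Output}
In the following theorems, $\ve$ and $C$ depend only on $n$ and $\Lambda$.

\begin{theorem}\label{Uniform}
Assume [A1]--[A2] with $T<\infty$. Then there is a rigid motion $\Theta$, with $|\Theta(0)|\leq\frac1{10}e^{-T/2}$, such that
\[\sup_{B_\rho}|\nw(U\circ\Theta)|\leq C\rho^{2+\sigma}\quad\text{for}\quad e^{-T/2}\leq\rho\leq\tfrac12.\]
In the even case, one may take $\Theta$ to be the identity.
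\end{theorem}

\begin{theorem}\label{Leading}
Assume [A1]--[A3] with $T=\infty$. Then the asymmetry has a profile $(\vp,2+\sigma,0)$ with $\bar\vp=0$, and
\begin{equation}\label{Remainder}
\|e^{\sigma\tau/2}w-\vp\|_{L^2(\{|y|\leq1\})}\leq C/\tau\quad\text{for}\quad\tau\geq C.
\end{equation}
\end{theorem}

\begin{theorem}\label{Rates}
Assume [A1]--[A3] with $T=\infty$. Then either $E(\tau)=O(e^{-N\tau})$ for every $N$, or the second alternative in part~\textsc{(iii)} of the Main Theorem holds.
\end{theorem}

\subsection{Structure}
Section~\ref{Axis} bounds $D$ and $E$ by local $L^2$ norms of $u$ and $w$. Section~\ref{Decompose} uses this to localize equation~\eqref{Eq-u}, with errors in the equation for $w$ that are proportional to the asymmetry. Section~\ref{Sym} controls $\bar u$, assuming that the asymmetry decays at some exponential rate. Section~\ref{Asym} first proves such a rate, without using Section~\ref{Sym}, and then improves it to the sharp one.

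\section{Estimates near the axis}\label{Axis}

\begin{lemma}\label{Barrier}
Let $0<\eta<1/2$, and let $V\in\cS(B_e)$ satisfy $|\nabla(V-U_0)|\leq\eta$. Let $h=K\cdot\nabla V$ for a Killing field $K$. Then, with $C=C(n,\Lambda)$,
\[\sup_{B_1\cap\{|z|\leq\eta\}}|h|\leq\sup_{B_2\cap\{|z|=\eta\}}|h|+C\eta\sup_{B_2}|h|.\]
\end{lemma}

\begin{proof}
Put $q:=|\nabla V|$. Where $q>0$, put $a:=\mathrm{Id}-\nu\otimes\nu$. The linearization of \eqref{LevelSet} at $V$ is
\[\cP h:=a^{ij}h_{ij}-\frac2q\,\nabla^2V(\nu,a\nabla h).\]
Since \eqref{LevelSet} is invariant under isometries, $\cP h=0$ and $\cP V_i=0$. The chain rule then gives
\[\cP q=\frac1q\,a^{ij}a^{i'j'}V_{ii'}V_{jj'}\geq\frac{(a^{ij}V_{ij})^2}{nq}=\frac1{nq}.\]

Fix $|y_0|\leq1$, and let $Z:=\{|z|<\eta,\ |y-y_0|<1/2\}\subset B_2$. On $Z$ we have $q\leq2\eta<1$, and so $\cP(4|y-y_0|^2)\leq8(k+\Lambda)/q$. With $C_1:=9n(k+\Lambda)$, the function
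\[\Psi:=4|y-y_0|^2+C_1(2\eta-q)\]
therefore satisfies $\cP\Psi<0$ where $q>0$. It is nonnegative on $Z$, and it is at least $1$ where $|y-y_0|=1/2$.

Let $M'$ and $M$ be the two suprema on the right side of the claim, and assume $M>0$. The continuous function $\pm h-M'-M\Psi$ is nonpositive on $\partial Z$. It is also nonpositive on $\{q=0\}$, because $h$ vanishes there. Elsewhere it is a strict subsolution for $\cP$, so it has no interior maximum there. Hence it is nonpositive on $Z$. At $y=y_0$, this gives $|h|\leq M'+2C_1\eta M$.
\end{proof}

\begin{lemma}\label{Local}
Given $0<\eta<1/2$, there are $S\geq2$ and $C_\eta$ such that, if $\ve$ is small depending on $\eta$, then for $2S\leq\tau\leq T-S$,
\begin{align}
E(\tau)&\leq C_\eta[w]_\tau+C\eta E(\tau-2),\label{Local-E}\\
D(\tau)&\leq C_\eta[u]_\tau+C\eta D(\tau-2)+\eta^2D\big(\tau+2\log\tfrac1\eta\big).\label{Local-D}
\end{align}
Here $[\,\cdot\,]_\tau$ is the $L^2$ norm on $\Sp^m\times\{|y|\leq S\}\times[\tau-S,\tau+S]$, and $C$ is independent of $\eta$.
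\end{lemma}

\begin{proof}
Let $x\in B_2$ with $|z|\geq\eta$. Then $U_\tau(x)=-s^2$ with $\eta/2\varrho\leq s\leq2$. So $x/s$ lies on the graph of $u$ at time $\tau-2\log s$, over the set $|y|\leq4\varrho/\eta$. For $S$ large and $\ve$ small, Lemma~\ref{Graph} applies there by \eqref{Scaling}. At $x$, it gives
\[|\nw U_\tau|\leq C_\eta[w]_\tau,\qquad |Q_\tau|+|\nabla_yU_\tau|\leq C_\eta[u]_\tau.\]
Now $|\nw U_\tau|$ is the maximum of $K\cdot\nabla U_\tau$ over the unit-speed rotations $K$ of $2$-planes in $\R^{m+1}$. So Lemma~\ref{Barrier} and \eqref{Scaling} give \eqref{Local-E}. Taking $K$ to be a translation of $\R^k$ gives
\[\sup_{B_1}|\nabla_yU_\tau|\leq C_\eta[u]_\tau+C\eta D(\tau-2).\]
To finish, note that $D(\tau)\leq\sup_{|z|\leq1}|Q_\tau(z,0)|+2\sup_{B_1}|\nabla_yU_\tau|$. We have bounded $Q_\tau(z,0)$ for $|z|\geq\eta$. For $|z|\leq\eta$, scaling bounds it by the last term of \eqref{Local-D}.
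\end{proof}

The barrier also converts the first line of \eqref{Profile} into the second.

\begin{lemma}\label{Transfer}
Let $T=\infty$, let $\vp$ have degree $d$ with $\bar\vp=0$, and put $\psi:=\tau^pe^{(1-d/2)\tau}$. If $E=O(\psi)$ and $w/\psi\to\vp$ in $L^2_{\rm loc}$, then the asymmetry has profile $(\vp,d,p)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{Graph} and \eqref{Scaling}, $w/\psi$ is bounded in every $C^j_{\rm loc}$. Hence it converges in $C^\infty_{\rm loc}$.

Let $x\in B_2$ with $|z|\geq\eta$, and write $U_\tau(x)=-s^2$. Then $s=r/\varrho+o(1)$, and \eqref{Dictionary} gives
\[\nw U_\tau(x)=(2+o(1))\,s^2\,\nw w(\omega,y/s,\tau-2\log s).\]
Since $\psi(\tau-2\log s)/\psi(\tau)=s^{d-2}+o(1)$, we get $\nw U_\tau/\psi\to\nw P_\vp$ uniformly on $B_2\cap\{|z|\geq\eta\}$.

Each term of $P_\vp$ is $r^{d_\ell}Y_\ell$ times a polynomial in $(r^2,y)$, with $d_\ell\geq1$. So $|\nw P_\vp|\leq Cr$ on $B_2$. By Lemma~\ref{Barrier}, $|\nw U_\tau|/\psi\leq C\eta+o(1)$ on $B_1\cap\{|z|\leq\eta\}$. As $\eta$ is arbitrary, the convergence is uniform on $B_1$. Integrating over $\Sp^m$ gives $(U_\tau-\bar U_\tau)/\psi\to P_\vp$ uniformly on $B_1$. Now take $\tau=-2\log|x|$.
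\end{proof}

\section{Evolution equations for the decomposition}\label{Decompose}

Fix $N\geq2$. We take $N=2$ except in the proof of Theorem~\ref{Rates}. Unless stated otherwise, constants depend on $n$, $\Lambda$, and $N$, but not on $\ve$ or $T$. Set $\gamma:=1/20m$, and define
\[\delta(\tau):=\max\Big\{e^{-\gamma\tau},\ \sup_{0\leq s\leq T}e^{-\gamma|\tau-s|}D(s)\Big\},\qquad
E^*(\tau):=\sup_{0\leq s\leq\tau}e^{-N(\tau-s)}E(s).\]
Then
\begin{equation}\label{Slow}
\delta(s)\leq e^{\gamma|s-\tau|}\delta(\tau),
\end{equation}
and $\delta\leq\ve$ on $[\tau_0,T]$, where $\tau_0:=\gamma^{-1}\log(1/\ve)$.

Let $\tau\geq\tau_0$ and $|y|\leq2\delta^{-1/4}$. The radius $R:=|y|+R_0$ satisfies $R\leq3\delta^{-1/4}\leq e^{\tau/2}$. By \eqref{Scaling}, $\sup_{B_R}|Q_\tau|\leq R^3\delta\leq27\ve^{1/4}$. So Lemma~\ref{Graph} applies, and it yields
\begin{equation}\label{Pointwise}
|u|_2+|w|_2\leq C(1+|y|)^3\delta,\qquad |w|_2\leq C(1+|y|)^{2+2N}E^*.
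\end{equation}
Fix a smooth function $\chi_0:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put
\[\chi:=\chi_0(\delta^{1/4}|y|),\qquad f:=\chi\bar u,\qquad g:=\chi w,\qquad J:=-1-\tfrac1m\Delta_\omega.\]
Then $\|f\|\leq C\delta$ and $\|g\|\leq CE^*$. The operator $J$ acts on spherical harmonics of degree $\ell$ as multiplication by $d_\ell-1$. In particular, it annihilates those of degree one.

\begin{lemma}
For almost every $\tau\in[\tau_0,T]$,
\begin{equation}\label{Coarse}
\|\partial_\tau f-Lf\|\leq C\delta^2,\qquad \|\partial_\tau g-Lg\|\leq C\delta E^*.
\end{equation}
If in addition $E^*(\tau)\leq\delta(\tau)^2$, then
\begin{equation}\label{Fine}
\|\partial_\tau f-Lf+\tfrac12f^2\|\leq C\delta^3,\qquad \|\partial_\tau g-Lg-fJg\|\leq C\delta^2E^*.
\end{equation}
\end{lemma}

\begin{proof}
Taylor's theorem and \eqref{Quadratic} give
\[\cN(u)=\cN(\bar u)+\bar u\,Jw+O\big(|u|_2^2|w|_2+|w|_2^2\big).\]
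The term $\cN(\bar u)=-\frac12\bar u^2+O(|u|_2^3)$ is independent of $\omega$, and $\bar u\,Jw$ has average zero. This splits \eqref{Eq-u} into equations for $\bar u$ and $w$. Multiply them by $\chi$ and use \eqref{Pointwise}; powers of $|y|$ have finite norm. The terms created by the cutoff are supported in $|y|\geq\delta^{-1/4}$. By \eqref{Slow} and \eqref{Pointwise}, they are bounded by a power of $1+|y|$ times $\delta$ in the first equation, and times $E^*$ in the second. The Gaussian weight makes their norms at most $C\delta^3$ and $C\delta^2E^*$.
\end{proof}

We apply Duhamel's formula to these equations on spectral subspaces of $L$. On a subspace where $L\leq\lambda$, we integrate forward, using $\|e^{sL}\|\leq e^{\lambda s}$. On a subspace where $L\geq\lambda$, we integrate backward, using $\|e^{-sL}\|\leq e^{-\lambda s}$. The next lemma closes the resulting estimates.

\begin{lemma}\label{Weights}
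Let $\tau_0\leq\tau_1\leq T$. Let $W>0$ be such that $\log W$ is $N$-Lipschitz and $WE$ is bounded on $[\tau_1,T]$. Then
\[\sup_{[\tau_1,T]}WE^*\leq CW(\tau_1)E^*(\tau_1)+C\sup_{[\tau_1,T]}W\|g\|.\]
\end{lemma}

\begin{proof}
Fix $\eta$ so that $C\eta e^{2N}\leq1/2$ in \eqref{Local-E}. For $\ve$ small, $\chi=1$ on $|y|\leq S$. Multiply \eqref{Local-E} by $W$, take the supremum over $[\tau_1+S,T-S]$, and absorb the last term. On the two end intervals of length $S$, use \eqref{Trivial}. This bounds $\sup WE$ as claimed. The bound for $WE^*$ follows because $W(\tau)e^{-N(\tau-s)}\leq W(s)$ for $s\leq\tau$.
\end{proof}

\section{Estimates to control the symmetric part}\label{Sym}

In this section we assume that $E^*\leq\delta^2$ on $[\tau_1,T]$ for some $\tau_1\geq\tau_0$. For a symmetric $k\times k$ matrix $A$, put $u_A:=Ay\cdot y-2\tr A$. These are the $\omega$-independent elements of $\ker L$. Decompose
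\[f=u_{A(\tau)}+b,\qquad b\perp\ker L.\]
One has $\|u_A\|^2=8|A|^2$. Diagonalizing $A$ and using $H_2^2=H_4+8H_2+8$ shows that the projection of $u_A^2$ onto $\ker L$ is $8u_{A^2}$. Since $f^2-u_A^2=b(f+u_A)$, estimates \eqref{Pointwise} and \eqref{Fine} give
\begin{equation}\label{Riccati}
A'=-4A^2+O\big(\delta\|b\|+\delta^3\big).
\end{equation}
This Riccati equation also underlies the normal form in \cite{SX}. Here we use its trace as a Lyapunov function.

\begin{proposition}\label{Dini}
If $\tau_1\leq s_1<s_2\leq T$ and $s_2<\infty$, then
\[\int_{s_1}^{s_2}\big(\delta^2+\|b\|\big)\,d\tau\leq C\big(\delta(s_1)+\delta(s_2)\big).\]
\end{proposition}

\begin{proof}
Put $\beta:=\delta(s_1)+\delta(s_2)$ and $\Phi:=\int\delta^2$, with all integrals over $[s_1,s_2]$. The eigenvalues of $L$ that occur in $b$ have modulus at least $1/2$. So \eqref{Coarse}, \eqref{Slow}, and Duhamel's formula give
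\begin{equation}\label{b-bound}
\|b(\tau)\|\leq C\beta\big(e^{-(\tau-s_1)/2}+e^{-(s_2-\tau)/2}\big)+C\delta(\tau)^2.
\end{equation}
Hence $\int\|b\|\leq C(\beta+\Phi)$. Integrating the trace of \eqref{Riccati} gives $\int|A|^2\leq C\beta+C\ve\Phi$. Since $\|b\|\leq C\ve$ and $\|g\|\leq C\delta^2$, it follows that
\[\int\|\chi u\|^2=\int\big(8|A|^2+\|b\|^2+\|g\|^2\big)\leq C\beta+C\ve\Phi.\]

Next, fix $\eta$ small, square \eqref{Local-D}, and integrate over $[s_1+S,s_2-S]$. Within distance $S$ of either endpoint, $D\leq\delta\leq C\beta$. Absorbing the two terms with small coefficients, we get
\[\int D^2\leq C\int\|\chi u\|^2+C\beta^2.\]
For $\tau\in[s_1,s_2]$, the definition of $\delta$ gives
\[\delta(\tau)^2\leq\beta^2\big(e^{-2\gamma(\tau-s_1)}+e^{-2\gamma(s_2-\tau)}\big)+\sup_{s_1\leq s\leq s_2}e^{-2\gamma|\tau-s|}D(s)^2.\]
Also $D(s)^2\leq e^2\int_{s-1}^sD^2$ by \eqref{Trivial}. Integrating in $\tau$ yields $\Phi\leq C\int D^2+C\beta^2$. Altogether, $\Phi\leq C\beta+C\ve\Phi$, which proves the proposition for small $\ve$.
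\end{proof}

\begin{proposition}\label{Normal}
If $T=\infty$, then $\delta\leq C/\tau$ and $\|b\|\leq C/\tau^2$ on $[\tau_1,\infty)$, where $C$ may also depend on $\tau_1$. Moreover, there is an orthogonal projection $\Pi$ of $\R^k$ such that $4\tau A=\Pi+O(\tau^{-1/2})$, with a constant that may depend on $U$.
\end{proposition}

\begin{proof}
By [A3], $\delta\to0$. So $\Phi(\tau):=\int_\tau^\infty\delta^2$ satisfies $\Phi\leq C\delta$. This says that $(1/\Phi)'\geq C^{-2}$, whence $\Phi\leq C/\tau$. By \eqref{Slow}, $\delta^2\leq C\Phi$. By \eqref{b-bound}, $\|b\|\leq C\delta^2$. By \eqref{Riccati}, $|A|\leq C\Phi$. Hence $\|\chi u\|\leq C/\tau$.

Now multiply \eqref{Local-D} by $\min\{\tau,\tau_*\}$, take the supremum over $\tau$, absorb the last two terms, and let $\tau_*\to\infty$. This gives $D\leq C/\tau$, and so $\delta\leq C/\tau$ and $\|b\|\leq C/\tau^2$.

The bounded matrix $G:=4\tau A$, as a function of $s:=\log\tau$, satisfies
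\[G'=G-G^2+O(e^{-s}).\]
By Weyl's inequality, each ordered eigenvalue satisfies $\zeta'=\zeta-\zeta^2+O(e^{-s})$ almost everywhere. A bounded solution of this equation tends to $0$ or $1$. Both zeros are hyperbolic, with linearization $\pm1$, so the error is $O(e^{-s/2})$. Thus $G-G^2$ and $G'$ are $O(e^{-s/2})$, and $G$ converges at that rate to a projection.
\end{proof}

We rotate $\R^k$ so that $\Pi$ is the projection onto the coordinates $y_i$, $i\in I$.

\section{Estimates to control the asymmetric part}\label{Asym}

The function $g$ contains only modes with $\ell\geq1$, and in the even case only modes with $\ell$ even. Write
\[g=g_++g_0+g_-,\]
where the three terms collect the degrees $d\leq2$, $d=2+\sigma$, and $d>2+\sigma$. No other degrees occur, because $d_1=1$, $d_2=2+2/m$, and $d_\ell>3$ for $\ell\geq3$. More precisely:
\begin{itemize}
\item $g_+$ is a combination of the $\omega_i$ and $\omega_iy_j$, on which $L\geq0$. It vanishes in the even case.
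\item $g_0$ has eigenvalue $-\sigma/2\leq-10\gamma$. It is a combination of functions $Y_1H_\alpha$ with $|\alpha|=2$, and of functions $Y_2$ that do not depend on $y$.
\item $g_-$ lies in a subspace on which $L\leq-\sigma/2-10\gamma$.
\end{itemize}

\subsection{Proof of Theorem~\ref{Uniform}}
The claim is trivial for bounded $T$, so we take $T$ large.
\smallskip

\textsc{(Step i)} \emph{Choice of axis.} We arrange that
\begin{equation}\label{Gauge}
\big\langle\chi_0(|y|)\,u(\cdot,T),\,\omega_iy^\alpha\big\rangle=0\quad\text{for all $i$ and $|\alpha|\leq1$}.
\end{equation}
This is automatic in the even case. In general, translate the rescaled slice at time $T$ by $c\in\R^{m+1}$, and apply the rotation whose generator maps $(0,y)$ to $(\Gamma y,0)$. For the exact cylinder, this changes $u$ by $\varrho^{-1}\omega\cdot(c+\Gamma y)$ to first order. So the map from $(c,\Gamma)$ to the moments in \eqref{Gauge} has invertible differential at the origin. By Lemma~\ref{Graph}, the corresponding map for our slice is $C\ve$-close to it in $C^1$. Hence it has a zero, and $|c|+|\Gamma|$ is bounded by $C$ times the original moments, which are $O(\ve)$.

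Let $\Theta$ be the resulting change of coordinates in the original scale, so that $|\Theta(0)|\leq C\ve e^{-T/2}$. Then $U\circ\Theta$ satisfies [A2] for $2\leq\tau\leq T$, with $C\ve$ in place of $\ve$. After shifting $\tau$ by $2$ and renaming $\ve$, we may assume [A1], [A2], and \eqref{Gauge}. It remains to prove that $E\leq Ce^{-\sigma\tau/2}$.

By \eqref{Gauge}, $\langle\chi_0g,g_+\rangle=0$ at time $T$. The form $\langle\chi_0\,\cdot,\cdot\rangle$ is positive definite on the finite-dimensional space containing $g_+$. Therefore
\begin{equation}\label{Terminal}
\|g_+(T)\|\leq C\|g_0(T)+g_-(T)\|.
\end{equation}

\textsc{(Step ii)} \emph{A first exponential rate.} Let $W:=e^{4\gamma\tau}$, $X:=\sup_{[\tau_0,T]}WE^*$, and $X_0:=W(\tau_0)E^*(\tau_0)$. Integrating \eqref{Coarse} forward gives
\[W\|g_0+g_-\|\leq CX_0+C\ve X.\]
Integrating backward from \eqref{Terminal} gives the same bound for $W\|g_+\|$. By Lemma~\ref{Weights}, $X\leq CX_0+C\ve X$. Hence $E^*\leq Ce^{-4\gamma(\tau-\tau_0)}$. For $\tau\geq\tau_1:=3\tau_0$, this implies $E^*\leq e^{-2\gamma\tau}\leq\delta^2$. So \eqref{Fine} holds on $[\tau_1,T]$, and Proposition~\ref{Dini} gives
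\begin{equation}\label{Summable}
\int_{\tau_1}^T\big(\delta^2+\|b\|\big)\,d\tau\leq C\ve.
\end{equation}

\textsc{(Step iii)} \emph{The sharp rate.} Now let $W:=e^{\sigma\tau/2}$, $X:=\sup_{[\tau_1,T]}WE^*$, and $X_1:=W(\tau_1)E^*(\tau_1)$. By \eqref{Coarse} and \eqref{Slow},
\begin{equation}\label{Minus}
W\|g_-\|\leq CX_1e^{-10\gamma(\tau-\tau_1)}+C\delta X.
\end{equation}
We next project the term $fJg$ in \eqref{Fine} onto the modes of $g_0$. Since $f$ is independent of $\omega$, the operator $fJ$ preserves the spherical degree $\ell$. For $\ell=1$ the projection vanishes, because $J$ does. If $g_0$ contains a mode $Y_2$, then
\[\langle fJg,Y_2\rangle=(d_2-1)\big(\langle f,1\rangle\langle g_0,Y_2\rangle+\langle g_-,fY_2\rangle\big).\]
Moreover, $\langle f,1\rangle=\langle b,1\rangle$, because $u_A\perp1$. Thus $A$ does not act on $g_0$ at first order, and
\begin{equation}\label{Zero}
\|\partial_\tau(Wg_0)\|\leq C\big(\|b\|+\delta^2\big)X+C\delta\,W\|g_-\|.
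\end{equation}
Integrating \eqref{Zero} and using \eqref{Summable}--\eqref{Minus} gives $W\|g_0\|\leq CX_1+C\ve X$. The same bound for $W\|g_+\|$ follows from \eqref{Terminal} and \eqref{Coarse} by integrating backward. Lemma~\ref{Weights} now gives $X\leq CX_1+C\ve X$.

We fix $\ve$ small enough to absorb the last term. Then $\tau_1$ and the bound for $X_1$ depend only on $n$ and $\Lambda$, and $E\leq Ce^{-\sigma\tau/2}$. \qed

\subsection{Proof of Theorem~\ref{Leading}}
Apply Theorem~\ref{Uniform} on each finite interval $[0,T']$. By [A3], the moments in \eqref{Gauge} at time $T'$ tend to zero as $T'\to\infty$. So the rigid motions of Step~\textsc{i} tend to the identity, and $E\leq Ce^{-\sigma\tau/2}$ for $U$ itself.

It follows that $WE^*\leq C$ for $W=e^{\sigma\tau/2}$, and that $E^*\leq\delta^2$ for $\tau\geq\tau_1(n,\Lambda)$. Proposition~\ref{Normal} and \eqref{Minus} give $W\|g_-\|\leq C/\tau$. Integrating \eqref{Coarse} backward from infinity, where $g_+\to0$, gives $W\|g_+\|\leq C/\tau$. By \eqref{Zero}, $\|\partial_\tau(Wg_0)\|\leq C/\tau^2$. So $Wg_0$ has a limit $\vp$, and $\|Wg-\vp\|\leq C/\tau$. This proves \eqref{Remainder}, and Lemma~\ref{Transfer} gives the profile. \qed

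\subsection{Proof of Theorem~\ref{Rates}}
Suppose that
\[\mu:=\sup\{\mu':E=O(e^{-\mu'\tau})\}\]
is finite. By Theorem~\ref{Leading} and its proof, $\mu\geq\sigma/2$. Take $N:=\mu+2$. By [A3], we may shift $\tau$ so that $\ve$ is small enough for this $N$. In this proof, constants may depend on $U$. Choose $\tau_1\geq\tau_0$ so that $E^*\leq\delta^2$ on $[\tau_1,\infty)$.

Write $e^{\mu\tau}g=a+a^\perp$, where $a$ is the component in $\ker(L+\mu)$. Put $F:=e^{\mu\tau}E^*$, which grows subexponentially. Choose $\vartheta\in(0,1)$ so that every eigenvalue of $L$ other than $-\mu$ is at distance at least $2\vartheta$ from $-\mu$. Define
\[\hat F(\tau):=\sup_{s\geq\tau_1}e^{-\vartheta|\tau-s|}F(s),\qquad \hat a(\tau):=\sup_{s\geq\tau_1}e^{-\vartheta|\tau-s|}\|a(s)\|.\]
By the maximality of $\mu$, the function $e^{\vartheta s}F(s)$ is unbounded. Hence $e^{\vartheta\tau}\hat F(\tau)\to\infty$.

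We first show that $a$ dominates; this step is in the spirit of the Merle--Zaag lemma \cite{MZ98}. Integrate the faster modes forward from $\tau_1$, and the slower modes backward from infinity. Since $\delta\leq C/\tau$, estimate \eqref{Coarse} gives
\begin{equation}\label{Perp}
\|a^\perp(\tau)\|\leq Ce^{-2\vartheta\tau}+C\int_{\tau_1}^\infty e^{-2\vartheta|\tau-s|}\frac{F(s)}s\,ds\leq\frac C\tau\hat F(\tau).
\end{equation}
Lemma~\ref{Weights}, with weight $W(s)=e^{\mu s-\vartheta|\tau-s|}$, then gives
\[\hat F(\tau)\leq Ce^{-\vartheta\tau}+C\hat a(\tau)+C\sup_{s\geq\tau_1}e^{-\vartheta|\tau-s|}\,\frac{\hat F(s)}s.\]
For a large fixed $\tau_2$, the times $s\geq\tau_2$ contribute at most $\hat F(\tau)/2$ to the last term. The times $s\leq\tau_2$ contribute $O(e^{-\vartheta\tau})$. Hence $\hat F\leq C\hat a$ for large $\tau$, and $e^{\vartheta\tau}\hat a(\tau)\to\infty$. In particular, $-\mu$ is an eigenvalue, say $-\mu=1-d/2$.

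The supremum defining $\hat a(\tau)$ is attained at some time $s$. At that time $\hat a(s)=\|a(s)\|$. Also $s\to\infty$ as $\tau\to\infty$, because $e^{\vartheta\tau}\hat a(\tau)\leq e^{\vartheta s}\|a(s)\|$. By \eqref{Coarse}, $\|a'\|\leq C\hat a/\tau$ for large $\tau$. So $\log\|a\|$ is $(\vartheta/2)$-Lipschitz near $s$. If $s\neq\tau$, then moving $s$ toward $\tau$ would increase $e^{-\vartheta|\tau-s|}\|a(s)\|$. Therefore $s=\tau$. With \eqref{Perp}, this shows that for large $\tau$,
\begin{equation}\label{Dominant}
0<F\leq C\|a\|,\qquad \|a^\perp\|\leq C\|a\|/\tau.
\end{equation}

By Proposition~\ref{Normal}, $f=\frac1{4\tau}\sum_{i\in I}(y_i^2-2)+O(\tau^{-3/2})$ in norm. The product $(y_i^2-2)H_\alpha$ equals $4\alpha_iH_\alpha$ plus Hermite polynomials of order $|\alpha|\pm2$. So \eqref{Fine} and \eqref{Dominant} give
\[a'=\tau^{-1}Ma+O\big(\tau^{-3/2}\|a\|\big),\qquad M(Y_\ell H_\alpha):=(d_\ell-1)\Big(\sum_{i\in I}\alpha_i\Big)Y_\ell H_\alpha.\]
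In the variable $s=\log\tau$, this can be written as a linear system $da/ds=(M+M_1(s))a$, with $M$ constant, real, and diagonal, and with $M_1$ integrable. By Levinson's theorem \cite[Theorem~1.3.1]{Ea89}, such a system has a basis of solutions $e^{p_js}(e_j+o(1))$, where the $e_j$ form an eigenbasis of $M$ and $Me_j=p_je_j$. Thus $a=\tau^p(\vp+o(1))$ with $\vp\neq0$ and $M\vp=p\vp$. By \eqref{Dominant}, Lemma~\ref{Transfer} applies and completes the proof. \qed

\section{Proof of the Main Theorem}

\begin{proof}[Proof of parts \textsc{(i)}--\textsc{(iii)}]
By Proposition~\ref{Arrival}, a rescaling of $U$ satisfies [A1]--[A3] with $T=\infty$. Part~\textsc{(iii)} follows from Theorem~\ref{Rates}. Part~\textsc{(i)} follows from Theorem~\ref{Leading} and the description of $g_0$. Indeed, the function $\vp=\frac{\varrho}{4m}\,\omega\cdot(\sK(y,y)-2\tr\sK)$ has $P_\vp=P_\sK$, and the functions $\vp=Y_2$ give the $P_\sB$.

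For part~\textsc{(ii)}, take $\ve$ from Theorem~\ref{Uniform} and the corresponding $\ve'$ from Proposition~\ref{Stable}. Choose $\rho_2$ so that $U$ has an $(\ve'/2)$-neck at $(0,\rho_2)$. By continuity, it has an $\ve'$-neck at $(x_0,\rho_2)$ for all small $x_0$. Suppose that it also has an $\ve'$-neck at $(x_0,\rho)$, with $\rho\leq\rho_2/2$. Then Proposition~\ref{Stable} gives [A2], after recentering and rescaling, with $e^{-T/2}=\rho/\rho_2$. Now apply Theorem~\ref{Uniform}.
\end{proof}

Two lemmas prepare for the examples.

\begin{lemma}\label{Continuity}
Let $U^j,U\in\cS(B)$ be arrival times as in Proposition~\ref{Arrival}, with $U^j\to U$ uniformly. Let $x_j\to0$ and $0$ be singular points of $U^j$ and $U$, all modeled on $\Sp^m\times\R^k$. Then the axes converge, and so do the leading terms $\vp$ of part~\textsc{(i)}, in suitable converging coordinates.
\end{lemma}

\begin{proof}
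The convergence holds in $C^1_{\rm loc}$. Given $\ve$, Proposition~\ref{Stable} provides a scale $\rho_2$ such that, for large $j$, the function $U^j$ satisfies [A1]--[A3] below that scale, about $x_j$ and its own axis. As $\ve$ is arbitrary, the axes converge. Now fix $\ve$ as in Theorem~\ref{Leading}. For each large $\tau$, the functions $w^j(\cdot,\tau)$ converge to $w(\cdot,\tau)$ on $|y|\leq1$. Since \eqref{Remainder} is uniform in $j$, the leading terms converge on $|y|\leq1$. They lie in a fixed finite-dimensional space of polynomials, so they converge.
\end{proof}

\begin{lemma}\label{Sign}
Let $K:=z_2\partial_{z_1}-z_1\partial_{z_2}$. Suppose that $u$ is invariant under $\mathrm O(1)\times\mathrm O(m)$ acting on $\omega$, and that $Ku>0$ where $\omega_1,\omega_2>0$. Then the asymmetry has a profile $(\vp,2+2/m,0)$ with $\vp\neq0$.
\end{lemma}

\begin{proof}
On $\{\omega_1,\omega_2>0,\ |y|<1\}$, the function $Ku$ is a positive solution of the linearization of \eqref{Eq-u}. This equation is uniformly parabolic with bounded coefficients. The Harnack inequality gives $Ku\geq ce^{-C\tau}$ at a fixed interior point. So Theorem~\ref{Rates} provides a profile $(\vp,d,p)$ with $\vp\neq0$.

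The function $\vp$ depends on $\omega$ only through $\omega_1^2$, and $\bar\vp=0$. Hence $K\vp\not\equiv0$. Since $\omega_1\omega_2K\vp\geq0$, we get $\langle K\vp,\omega_1\omega_2\rangle>0$. Thus $\vp$ has a nonzero component with $\ell=2$ and $\alpha=0$. This forces $d=2+2/m$ and $p=0$.
\end{proof}

\begin{proof}[Proof of part \textsc{(iv)}]
For $m\geq2$, take the flow of a prolate ellipsoid of revolution about the $z_1$-axis in $\R^{m+1}$, and form its product with $\R^k$. The ellipsoid shrinks to a round point \cite{Hu84}. The Jacobi field $\langle K,\nu\rangle$ vanishes where $z_1z_2=0$, and it initially has a strict sign where $z_1,z_2>0$. The maximum principle preserves that sign, so Lemma~\ref{Sign} applies. (The sharpness of this rate at round points goes back to \v{S}e\v{s}um \cite{Se08}.)

For $m=k=1$, take a thin torus of revolution. It is mean convex and shrinks to a circle of cylindrical singularities \cite{CMP15}. Let $\kappa>0$ be the curvature of that circle. In coordinates centered at one of its points, the symmetry of the torus reads
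\[(1-\kappa z_1)\,\partial_yU+\kappa y\,\partial_{z_1}U=0.\]
Since $\partial_{z_1}U=-z_1+o(|x|)$, integration in $y$ gives
\[U(z,y)-U(z,0)=\tfrac12\kappa y^2z_1+o(|x|^3).\]
Comparison with part~\textsc{(i)} shows that $\sK=(\kappa,0)\neq0$. Products with $\R^{k-1}$ cover $m=1$ and all $k$.

Now consider tori converging smoothly to this one, with no symmetry assumed. They are mean convex and uniformly noncollapsed. So near the circle, their arrival times lie in $\cS$ for a fixed $\Lambda$ \cite{HK17,CM16}. The arrival times converge uniformly by the comparison principle, and the singular points converge to the circle. By Lemma~\ref{Continuity}, every cylindrical singularity of a sufficiently close torus has $\sK\neq0$. The singularities of a mean convex flow in $\R^3$ are spherical or cylindrical. Those at the first singular time are not spherical, because the surface is a connected torus until then. Finally, for generic closed surfaces in $\R^3$, every singularity at the first singular time is spherical or a nondegenerate neckpinch \cite{Sz}.
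\end{proof}

\begin{proof}[Proof of the Corollary]
Continue the solution past time $0$ as a unit-regular Brakke flow \cite{Il94}. By \cite{GKS}, its tangent flow at the origin is the cylinder about the $\xi$-axis, and $\sR$ is $\pi$-periodic in $\theta$. So we are in the even case, with $\sigma=2$. Theorem~\ref{Leading} gives the expansion of $\sR-\bar\sR$.

Suppose that the initial radius satisfies the monotonicity hypothesis. On the strip $0<\theta<\pi/2$, the function $-\partial_\theta\sR$ solves a linear parabolic equation, with zero boundary values and nonnegative, nonzero initial data. By \cite[Section~4.2]{GKS}, it grows at most linearly in $\xi$, and the coefficients are bounded on compact time intervals. The weak and strong maximum principles make it positive. Lemma~\ref{Sign} then gives $c\neq0$.

It remains to prove that $|\partial_\theta\sR|\leq C\sR^3$. Take any sequence of points on the flow, at axial positions $\xi_j\to0$ and times $t_j\nearrow0$. Their radii $\sR_j$ tend to zero. By \cite[Section~4.2]{GKS}, $|\partial_\xi\sR|+|\partial_\theta\sR|/\sR\leq C$. Hence the outward normal $\mathbf n$ satisfies $\mathbf n\cdot\omega\geq c_1>0$.

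Rescale by the mean curvature at these points. By \cite[Theorems~1.2, 1.12, and 1.15]{BL2}, a subsequence converges smoothly, up to the rescaled time of the points, to a sphere, an ancient oval, a bowl, or a cylinder. The first three have normals arbitrarily close to the direction of the $\xi$-axis, which contradicts $\mathbf n\cdot\omega\geq c_1$. So the limit is a cylinder.

The rescaled $\xi$-axes stay at bounded distance from it. Otherwise $\omega$ would become constant, while $\mathbf n$ takes opposite values. The bound $\mathbf n\cdot\omega\geq c_1$ forces the limiting line to be parallel to the cylinder and to lie inside it. By $\pi$-periodicity, that line is the axis of the cylinder.

Thus the flows, rescaled by $\sR_j^{-1}$ about the points $x_j:=(0,\xi_j)$, converge to the standard shrinking cylinder. This controls $U$ outside the tube of radius $2\sR_j$, and the Lipschitz bound on $\nabla U$ controls it inside. So for a large fixed $R$ and all large $j$, the function $U$ has an $\ve'$-neck at $(x_j,R\sR_j)$, with $O$ the identity and with $U(x_j)-R^2\sR_j^2<t_j$. Proposition~\ref{Stable} and the even case of Theorem~\ref{Uniform} give $|\partial_\theta U|\leq C\sR_j^4$ at the chosen points. There $|\partial_rU|=(1+o(1))\sR_j$, and so $|\partial_\theta\sR|\leq C\sR_j^3$. As $C$ does not depend on the sequence, the bound holds near $(0,0)$.
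\end{proof}

\appendix
\section{The arrival time near a cylindrical singularity}\label{Known}

\begin{proof}[Proof of Proposition~\ref{Arrival}]
We use the following results of Bamler--Lai \cite[Theorems~1.11 and 1.15]{BL2}, which extend \cite{CHH22} to all dimensions. Near a multiplicity-one cylindrical singularity, the time slices are the level sets of a continuous function $U$. This function is smooth at regular points, where the mean curvature vector is $\nabla U/|\nabla U|^2$. All nearby singularities are multiplicity-one cylinders or spheres. At each nearby regular point, the flow rescaled by $H$ is smoothly close, on a large parabolic ball, to a convex noncollapsed ancient flow.

The curvature estimates of \cite{HK17} for those models show that $1/H$ is comparable to the regularity scale, and that $|A|/H$, $|\nabla H|/H^2$, and $|\partial_tH|/H^3$ are bounded. Here $A$ is the second fundamental form. These quantities control all components of $\nabla^2U$, as in \cite{CM16}. So $\nabla U$, extended by zero on the singular set, is continuous and has bounded derivative where it is nonzero. It is therefore Lipschitz. The singular set has Hausdorff dimension at most $n-1$ \cite{Wh97}, so almost every line in a given direction misses it. Hence the extension is the gradient of $U$.

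The functions $U_\tau$ are thus precompact in $C^1_{\rm loc}$. By uniqueness of the tangent flow \cite{CM15}, any limit equals $t$ on $\{|z|=\sqrt{-2mt}\}$ for every $t<0$. So it equals $U_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Stable}]
Normalize $x_0=0$ and $U(0)=0$. We use the stability theorem for necks, due to Colding--Minicozzi \cite{CM15}, in the form stated in \cite[Section~1]{BL1}. It says the following. Suppose that at two negative times, the rescaled slices $(-t)^{-1/2}M_t$ are sufficiently close, smoothly on a large ball, to rotations of $\Sp^m(\varrho)\times\R^k$. Then at all intermediate times they are as close as desired to one fixed such cylinder.

Apply this at the times $-c\rho_2^2$ and $-c^2\rho_1^2$, where $c>0$ is small. For $\ve'$ small depending on $c$, Lemma~\ref{Graph} verifies the hypothesis. Let $\rho_1\leq\rho\leq\sqrt c\,\rho_2$. The conclusion makes $\rho^{-2}U(\rho\,\cdot\,)$ uniformly close to a fixed rotation of $U_0$ on $B_1$, outside a thin tube about the axis. The Lipschitz bound on $\nabla U$ extends the closeness across the tube and improves it to $C^1$. The remaining scales $\rho\geq\sqrt c\,\rho_2$ are covered by the neck at scale $\rho_2$. The fixed cylinder is close to those at both ends, so we may use the matrix $O$ from scale $\rho_1$ throughout.
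\end{proof}

\end{document}
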